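# Critical fluctuations for the three-dimensional Kawasaki–Kac model via relative entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Kawasaki dynamics for the Ising model with a positive definite Kac interaction on the three-dimensional torus, near the critical temperature. We prove that the rescaled magnetization converges to the renormalized conservative stochastic Cahn–Hilliard equation (Model B), up to the possible explosion time of the latter. The process starts out of equilibrium, under a relative entropy bound that is compatible with every initial profile. The proof applies the static replacement method of Jara and Menezes to a random product measure, and then renormalizes by an induction over scales.

## 1. Introduction

This article derives a singular stochastic PDE with a conservation law from a spin system. Giacomin, Lebowitz and Presutti [GLP] conjectured that the critical fluctuations of the Ising–Kac model are governed by the dynamical $\Phi^4$ equation under Glauber dynamics, and by the stochastic Cahn–Hilliard equation under Kawasaki dynamics. The Glauber case is known in dimensions one [BPRS, FR], two [MW] and three [GMW].

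The Kawasaki case has an additional difficulty. The current contains products of neighbouring spins, so it is not a function of the coarse-grained field. In dimension one there are partial results by Iberti [I] and a recent derivation by Zhang [Z]. The two-dimensional limit equation was constructed in [RYZ], and a continuum version of the model is studied in [W]. We treat dimension three, where a second, logarithmic renormalization appears and where we know of no earlier derivation.

Our starting point is the method of Jara and Menezes [JM]. They bound spatial sums by the Dirichlet form, using integration by parts along a flow and concentration under a product measure. The Feynman–Kac and entropy inequalities turn these static bounds into bounds on time integrals.

A critical Gibbs measure is far from every product measure. However, it becomes a product measure conditioned on its total spin once we condition on the Hubbard–Stratonovich field, a classical device used for functional inequalities in [BB]. We carry out the static replacement under this conditional measure. It shows that the Kawasaki generator acts like the generator of a diffusion with *additive Gaussian noise*, up to an error of small cost. The multiscale step follows ideas of [CY, GJ].

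This comparison concerns generators and gives no pathwise equation. The general theory of subcritical equations [BCCH] therefore does not apply to it directly, and we give a separate argument. It removes one dyadic scale at a time, in the spirit of [Ku, Du], using correctors as in the Itô trick of [GuJ]. Because the equation is of fourth order, its integrated drift is regular enough in time for Young integration, and this closes the expansion at second order.

## 2. Notation and Results

### 2.1. The Kawasaki process and the starting measure

Let $\mathbb T_N^3=\mathbb Z^3/N\mathbb Z^3$, $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, and
$$\gamma=N^{-1/4},\qquad \lambda=\gamma N=\gamma^{-3},\qquad \Theta=N^2\lambda^2 .$$
Note that $N^3=\lambda^4$. Fix a radial Schwartz function $\mathfrak K\ge0$ with $\hat{\mathfrak K}\ge0$, $\int\mathfrak K=1$ and $\int|x|^2\mathfrak K=6$. Compact support is allowed. Let $K$ be convolution on $\mathbb T_N^3$ with the periodization of $\gamma^3\mathfrak K(\gamma\,\cdot)$. For $\sigma\in\{-1,1\}^{\mathbb T_N^3}$ set
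$$\mathcal H(\sigma)=-\tfrac12\sum_x\sigma_x(K\sigma)_x,\qquad \mu(\sigma)\propto e^{-\beta\mathcal H(\sigma)} .$$

For a bond $b=(x,y)$, $y=x+e_i$, write $\nabla_bf=f_y-f_x$, and let $\sigma^b$ be $\sigma$ with the two spins exchanged. The *Kawasaki process* has generator
$$Lf=\sum_bc_b\,(f^b-f),\qquad f^b(\sigma)=f(\sigma^b),\qquad c_b=\mathfrak r\big(\beta(\mathcal H^b-\mathcal H)\big).$$
Here $\mathfrak r>0$ is locally Lipschitz, $\mathfrak r(0)=1$ and $\mathfrak r(s)=e^{-s}\mathfrak r(-s)$. This covers the Metropolis and heat-bath rates. The fluctuation field is
$$X^N(t,u)=\lambda\sum_{y\in\mathbb Z^3}\gamma^3\mathfrak K\big(\gamma(Nu-y)\big)\,\sigma_y(\Theta t),\qquad u\in\mathbb T^3 .$$

For a function $G$ on $\mathbb T^3$ put $\mathfrak m(G)=G(0)-\frac23\int G^3$. Fix $A\in\mathbb R$ and take
$$\beta=1+\frac{\mathfrak m(G_N)+A}{\lambda^2},\qquad G_N(u)=\sum_{k\ne0}\frac{\hat{\mathfrak K}(k/\lambda)\,e^{2\pi ik\cdot u}}{\lambda^2(1-\hat{\mathfrak K}(k/\lambda))}.\tag{2.1}$$
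The two terms of $\mathfrak m(G_N)$ are of order $\lambda$ and $\log\lambda$.

Let $\varrho$ be a smooth radial cutoff, equal to $1$ on $|k|\le\frac12$ and to $0$ on $|k|\ge1$. Let $\Pi_j$ be the Fourier multiplier $\varrho(k/2^j)$. Put $\delta_0=\Pi_0$, $\delta_j=\Pi_j-\Pi_{j-1}$ and $X_j=\delta_jX$. For small $\kappa>0$, let $\mathcal C$ be the closure of the smooth functions under
$$\|X\|=\sup_j2^{-(1/2+\kappa)j}\|X_j\|_\infty .$$

We assume the following about the law $\mu_0$ of $\sigma(0)$, for some $a>0$.

- **(H1)** $X^N(0)$ converges in law in $\mathcal C$ to some $X^{\rm in}$.
- **(H2)** The relative entropy satisfies $H(\mu_0|\mu)\le\gamma^{-5+a}$.
- **(H3)** With probability tending to one, $|\sum_{x\in B}(\sigma-K\sigma)_x|\le N^\kappa r^2$ for every $r\le N$ and every cube $B$ of side $r$.

### 2.2. The limit equation and critical fluctuations

The limit equation is formally
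$$\partial_tX=-\Delta^2X+\Delta\big(\tfrac13X^3-(\infty+A)X\big)+\sqrt2\,\operatorname{div}\dot{\mathcal W},\tag{2.2}$$
where $\dot{\mathcal W}$ is vector-valued space-time white noise. It is defined as the limit of the renormalized approximations
$$dY^n=-\Delta^2Y^ndt+\Delta\Pi_n^2\big(\tfrac13(Y^n)^3-(\mathfrak m(G^n)+A)Y^n\big)dt+\sqrt2\,\Pi_n\operatorname{div}d\mathcal W,$$
with $Y^n(0)=\Pi_nX^{\rm in}$ and $G^n$ the mean-zero kernel of $\Pi_n^2(-\Delta)^{-1}$.

Let $\tau_M$ be the first time a path has norm at least $M$. Processes *converge locally* if, for every $T$ and all but countably many $M$, the processes stopped at $\tau_M$ converge in law in $D([0,T];\mathcal C)$.

**Theorem 2.1 (Fluctuations).** *Let $a>0$, and let $\kappa>0$ be small enough depending on $a$.*

1. *The processes $Y^n$ converge locally to a continuous $\mathcal C$-valued process $X$, with lifetime $\lim_M\tau_M>0$.*
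2. *Under (2.1) and (H1)–(H3), the fields $X^N$ converge locally to the same process $X$.*

**Proposition 2.2 (Entropy of the starting measure).** *For $a<\frac12$ and every $X^{\rm in}\in\mathcal C$, there are mixtures of product measures satisfying (H1)–(H3).*

**Remark 2.3.** Part 1 fixes the meaning of (2.2), and part 2 is the new result. We do not study whether the lifetime is infinite. Whenever it is, the convergence holds on every bounded time interval without stopping. Assumption (H2) excludes deterministic initial configurations.

### 2.3. Structure of the fluctuations proof

**Step 1: Renormalization.** Section 3 defines a class of approximate martingale problems that contains the $Y^n$. We prove uniform bounds for this class and uniqueness for its limit problem.

**Step 2: Static replacement.** Section 4 compares $\Theta L$ with a generator of this class. The squared cost of the error is $\gamma^5$, relative to the scale of the martingale part.

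**Step 3: Closing the equation.** Section 5 deduces that, in equilibrium, the integrated error is small except with probability roughly $\exp(-\gamma^{-5})$. Assumption (H2) transfers this to our process.

**Step 4: Passing to the limit.** Section 6 proves tightness and identifies the limit points.

## 3. Model independent results

### 3.1. Definitions

All objects depend on a parameter $\lambda\to\infty$. Let $J$ be an integer with $2^J=\lambda^{1+o(1)}$. Let $\mathsf B$ and $\mathsf M=\Pi_J\mathsf M$ be even nonnegative multipliers that vanish at $0$ and converge pointwise to the symbols of $\Delta^2$ and $-\Delta$. Let $G$ be the mean-zero function with $\hat G=\mathsf M/\mathsf B$. We assume that, for $1\le j\le J+1$ and every $\epsilon>0$, the kernels satisfy
$$\begin{gathered}\|\delta_j\mathsf B\|_1\le C2^{4j},\qquad \|\delta_j\mathsf M\|_1\le C2^{2j},\qquad \|\delta_je^{-r\mathsf B}\|_1\le Ce^{-c_\epsilon r2^{(4-\epsilon)j}},\\ |\delta_jG(u)|\le C2^j(1+2^j|u|)^{-5}.\end{gathered}\tag{3.1}$$
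With $D$ the $L^2$ gradient, put $\mathcal L^0\Psi=\operatorname{tr}(\mathsf MD^2\Psi)-\langle\mathsf BX,D\Psi\rangle$. Wick products are taken with respect to the covariance $G$.

A *monomial* of degree $n\le5$ is a field
$$P(X)(u)=\int :\!X_{j_1}(u+y_1)\cdots X_{j_n}(u+y_n)\!:\ \mathsf k(dy),$$
where $\mathsf k$ is a signed measure. Its *mass* is $\|\mathsf k\|_{TV}$, its *level* is $\max j_p$, and its *size* is $\|\mathsf k\|_{TV}2^{(j_1+\dots+j_n)/2}$. An *operator* $R\mapsto\Phi R$ is given by the same formula with one more factor $\delta_{j'}R(u+y')$. The index $j'$ counts towards the level but not the size.

In this section, $\lesssim$ allows a factor $C'2^{C\kappa m}$, where $m$ is the largest of the indices $i,j,l$ involved. The constant $C$ is absolute, and $C'$ may depend on $\kappa$ and on the quantities $M,T,\Xi$ below. Sums of $m^C$ terms are absorbed in this factor.

Let $P$ have level $j$ and size $z$. The following rules follow from (3.1).

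1. If $\|X\|\le M$, then $\|P(X)\|_\infty\lesssim z$.
2. Sizes multiply, up to a constant, when a product is expanded by Wick's formula. Indeed, a contraction of $X_j$ with $X_l$ vanishes unless $|j-l|\le1$, and is then at most $C2^j$.
3. The semigroup of $\mathcal L^0$ applies $e^{-r\mathsf B}$ to each factor of a Wick product. So $\mathcal L^0P$ has size $\lesssim z2^{4j}$, and for $j\ge1$ the monomial $(-\mathcal L^0)^{-1}P$ has size $\lesssim z2^{-4j}$.
4. $P'R:=DP[\mathsf MR]$ is a sum of operators of size $\lesssim z2^{3j/2}$.
5. Let $\Psi=\delta_iP(u)$ with $i\le j$, and $\|X\|\le M$. The kernel of $\delta_i$ has norm $O(2^{i/2})$ in $L^{6/5}$ and $O(2^{3i/2})$ in $L^2$. Hence
$$\|\mathsf MD\Psi\|_{6/5}+\|\nabla D\Psi\|_2\le w:=C_M\,z\,2^{(2+(n-1)\kappa)j},\tag{3.2}$$
with $C_M$ polynomial in $M$. This also holds if $j$ is only an upper bound for the level.

Let $A_\lambda\to A$, and define
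$$\mathfrak d_j=\tfrac23\int(\Pi_jG)^3,\qquad F_j=\tfrac13:\!(\Pi_jX)^3\!:+(\mathfrak d_j-A_\lambda)X .$$

**Definition 3.1.** A *regularization* consists of the data above together with the following.

- **(R1)** A force $F=F_J+S_{J+1}$. Here $S_{J+1}$ is a sum of $O(J^5)$ monomials of level at most $J$, with mass $O(\lambda^{-1})$ in degree at most three and $O(\lambda^{-2})$ otherwise. We put $\mathcal L\Psi=\mathcal L^0\Psi-\langle\mathsf MF,D\Psi\rangle$.
- **(R2)** A càdlàg process $X^\lambda$, and a centred translation-invariant Gaussian field $\zeta$ with covariance operator at most $2\lambda^{-2}$. Both are fixed by $\Pi_J$. We write $Q$ for expectation over $\zeta$ alone, and $\widetilde\Psi(t)=Q[\Psi(X^\lambda(t)+\zeta)]$.
- **(R3)** Fix $M,T$, put $\tau=\tau_M\wedge T$, and take any list of at most $\lambda$ monomials. For $P$ in the list and $\Psi,w$ as in (3.2), the process
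$$\mathcal M^\Psi_t=\widetilde\Psi(t\wedge\tau)-\widetilde\Psi(0)-\int_0^{t\wedge\tau}\widetilde{\mathcal L\Psi}\,ds$$
is a martingale plus an error. The martingale has bracket rate at most $Cw^2$ and jumps at most $Cw2^{-2J}$. With probability tending to one, all the errors have increments at most $\lambda^{-c}w(|t-s|^{1/2}+2^{-2J})$, for some $c>0$.

All moments of $\|\zeta\|$ are bounded, so the rules above survive averaging by $Q$. By Itô's formula, $Y^n$ is a regularization with $\lambda=2^n$, $J=n+1$, $\zeta=0$, $S_{J+1}=0$ and no error.

For $1\le j\le J$ set
$$U_j=\tfrac13(-\mathcal L^0)^{-1}\big(:\!(\Pi_jX)^3\!:-:\!(\Pi_{j-1}X)^3\!:\big),\qquad \Phi_j=-U_j',\qquad S_j=\Phi_jF+(\mathfrak d_j-\mathfrak d_{j-1})X .$$
Then $U_j$ has level $j$ and size $\lesssim2^{-5j/2}$. The operator $\Phi_j$ has two factors of $X$, mass $\lesssim2^{-2j}$ and size $\lesssim2^{-j}$. Since $F_j-F_{j-1}=S_j-\mathcal LU_j$, we have
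$$F=F_n+\sum_{n<l\le J+1}S_l-\sum_{n<l\le J}\mathcal LU_l .\tag{3.3}$$

We measure a field $R$ at scale $j$ by
$$[R]_j=\max_{i\le j}\ \sup_{\substack{0\le s<t\le\tau\\ t-s\le2^{-4j}}}\ \frac{2^{4j}}{(2^{4j}(t-s))^{3/5}}\Big\|\delta_i\int_s^t\widetilde R\Big\|_\infty .$$
Clearly $[R]_j\le C\sup_t\|\widetilde R\|_\infty$. Subdividing intervals gives $[R]_i\le2[R]_j$ for $i\le j$.

### 3.2. Inequalities

The monomials used below form a deterministic list. At most $Cm^C$ of them are built from indices at most $m$. For every $\epsilon>0$ there is thus a tight family of random variables $\Xi\ge1$ such that, throughout the list,
$$\sup_u|\mathcal M^\Psi_t-\mathcal M^\Psi_s|\le\Xi\,2^{\epsilon m}\,w\,\big(|t-s|\vee2^{-4J}\big)^{1/2-\epsilon}.\tag{3.4}$$
To see this, apply Burkholder's inequality with a large exponent $p$ on each dyadic interval of length at least $2^{-4J}$. Then use $\|\delta_if\|_\infty\le C2^{3i/p}\|\delta_if\|_p$ and sum the $p$-th moments. We take $\epsilon$ much smaller than $\kappa$.

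**Lemma 3.2.** *Let $1\le j\le J$ and assume $[F]_j\le2^{8j/5}$.*

*(a) If $l\le j$, $2^{-4J}\le h\le2^{-4j}$ and $|t-s|\le h$, then*
$$\|X^\lambda_l(t)-X^\lambda_l(s)\|_\infty\lesssim2^{l/2}(2^{4j}h)^{9/20}.$$

*(b) If $\Phi$ has level at most $j$ and size $z$, and $l>j$, then*
$$[\Phi F]_j\lesssim z2^{8j/5},\qquad [\Phi S_l]_j\lesssim z\big([S_l]_j+2^{3j/2-l}\big).$$

*(c) If $P$ has level $j$ and size $z$, and $i\le j$, then*
$$[\mathcal LP]_i\lesssim z2^{4j}2^{-8(j-i)/5},\qquad [P]_i\lesssim z\big(2^{-8(j-i)/5}+2^{-9j/10}\big).$$

*Proof.* (a) Use $\mathcal LX_l=-\mathsf BX_l-\mathsf M\delta_lF$, the hypothesis and (3.4).

(b) Let $(R,\mathsf b)$ be $(F,1)$ or $(S_l,2^{-l})$. Counting masses and factors gives, in every $L^p(Q)$ and up to a factor $C'2^{C\kappa J}$,
$$\|R\|_\infty\le\mathsf b2^{3J/2},\qquad \|DR\|_{L^2\to L^2}\le\mathsf b2^{(3J-j)/2}.$$
More precisely, the second norm is at most $2^J$ for $F$ and $2^{3(J-l)/2}$ for $S_l$.

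Fix the points in the formula for $\Phi$. Let $\mathsf p$ be its Wick product divided by $2^{(j_1+\dots+j_n)/2}$, and let $\mathsf q=\delta_{j'}R(u+y')$. We have $\|D\mathsf p\|_2\lesssim2^j$. By the Gaussian Poincaré inequality, $|\widetilde{\mathsf p\mathsf q}-\widetilde{\mathsf p}\,\widetilde{\mathsf q}|$ is bounded, up to $C'2^{C\kappa J}$, by
$$\lambda^{-2}\,2^j\,2^{3j/2}\,\mathsf b2^{(3J-j)/2}\approx\mathsf b2^{3j/2}2^{-(J-j)/2}.$$

Now compare $\int_s^t\widetilde{\mathsf p}\,\widetilde{\mathsf q}$ with $\widetilde{\mathsf p}(s)\int_s^t\widetilde{\mathsf q}$ by repeated bisection. By (a), the $k$-th bisection changes the Riemann sum by
$$\lesssim2^k\big(2^{4j-k}(t-s)\big)^{9/20+3/5}\,2^{-4j}[R]_j .$$
This is summable in $k$, because $\frac9{20}+\frac35>1$. Stop when the mesh falls below $2^{-4J}$. The remaining error per unit time is at most $C'2^{C\kappa J}$ times
$$2^{-9(J-j)/5}\,\mathsf b2^{3J/2}=\mathsf b2^{3j/2}2^{-3(J-j)/10}.$$
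In both error terms the decay in $J-j$ absorbs $2^{C\kappa(J-j)}$. Integrating against $\mathsf k$ gives $[\Phi R]_j\lesssim z([R]_j+\mathsf b2^{3j/2})$.

(c) On an interval of any length $h$, the blocks of $\int\widetilde{\mathcal LP}$ of index at most $j$ are $\lesssim z(2^{4j}h)^{3/5}$. For $h\le2^{-4j}$ this follows from $\mathcal LP=\mathcal L^0P-P'F$ and (b). For larger $h$ it follows from (3.4) and rule 1. This is the first bound.

For the second, take $U=(-\mathcal L^0)^{-1}P$ and write $P=-\mathcal LU-U'F$. The operator $U'$ has size $\lesssim z2^{-5j/2}$, so the first bound and (b) apply. ∎

### 3.3. Induction over scales

**Proposition 3.3.** *There is $j_0$, depending only on $M,T,\Xi$ and the constants above, such that*
$$[F]_i\le2^{8i/5},\qquad [S_j]_i\le2^{3i/4-j/6}\qquad\text{for }j_0\le i<j\le J+1.\tag{3.5}$$
*Moreover, $[F-F_n]_i\le C'_i2^{-n/20}$ for $j_0\le i\le n\le J$.*

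*Proof.* We use downward induction on $i$, starting at $i=J$. Assume (3.5) at all scales above $i$. We claim that, for $j>i$,
$$[S_j]_i\lesssim2^{3i/2-j}+2^{-j/5}.\tag{3.6}$$

Call a monomial *small* if it has level $l\le\lceil4j/3\rceil$ and size $\lesssim2^{3l/2-j}$. Every small monomial obeys the bound in (3.6). For $l\le i$ this is rule 1. For $l>i$, Lemma 3.2(c) gives
$$2^{3i/2-j}2^{-(l-i)/10}+2^{3l/5-j}\lesssim 2^{3i/2-j}+2^{-j/5}.$$
By (R1), this proves (3.6) for $j=J+1$.

For $j\le J$, take $n=\min(\lceil4j/3\rceil,J)$ and insert (3.3) in the definition of $S_j$:
$$S_j=\big(\Phi_jF_n+(\mathfrak d_j-\mathfrak d_{j-1})X\big)+\sum_{n<l\le J+1}\Phi_jS_l-\sum_{n<l\le J}\Phi_j\mathcal LU_l .\tag{3.7}$$

*First term.* Expand $\Phi_jF_n$ by Wick's formula. All terms with at most one contraction are small. For the double contraction, let $g_r=e^{-r\mathsf B}\Pi_jG$. The kernel of $e^{-r\mathsf B}\Pi_j\mathsf M$ is $-\partial_rg_r$, and $\int_0^\infty2g_r^2\,\partial_rg_r\,dr=-\frac23(\Pi_jG)^3$. The double contraction therefore equals
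$$-\mathsf k_j*\Pi_nX,\qquad \mathsf k_j=\tfrac23\big((\Pi_jG)^3-(\Pi_{j-1}G)^3\big).$$
We have $\int\mathsf k_j=\mathfrak d_j-\mathfrak d_{j-1}$, and (3.1) gives $\int|u||\mathsf k_j(u)|\,du\le C2^{-j}$. Hence the blocks of index at most $i$ of $(\mathfrak d_j-\mathfrak d_{j-1})X-\mathsf k_j*\Pi_nX$ are $\lesssim2^{i-j}2^{i/2}$. This cancellation is the logarithmic renormalization.

*Second term.* Lemma 3.2(b) and (3.5) at scale $j$ bound it by
$$2^{-j}\sum_{l>n}\big(2^{3j/4-l/6}+2^{3j/2-l}\big)\lesssim2^{-j/4}.$$

*Third term.* Let $\Gamma$ be the carré du champ of $\mathcal L$. The product rule reads
$$\Phi_j\mathcal LU_l=\mathcal L(\Phi_jU_l)-(\mathcal L^0\Phi_j)U_l-2\Gamma(\Phi_j,U_l)+(\Phi_j'F)U_l .$$

- The field $\Phi_jU_l$ has level $l$ and size $\lesssim2^{-j-5l/2}$. By Lemma 3.2(c), the first summand contributes $\lesssim2^{3i/2-j}2^{-(l-i)/10}$.
- The next two summands have size $\lesssim2^{3j-5l/2}$. Indeed, $\Gamma$ replaces a pair of factors of index about $p\le j$ by a kernel bounded by $C2^{5p}$.
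- The last summand is an operator of level $l$ and size $\lesssim2^{j/2-5l/2}$, applied to $F$. It contributes $\lesssim2^{j/2-9l/10}$.

Summing over $l>4j/3$ proves (3.6).

It follows that $[S_j]_i\lesssim2^{3i/4-j/5}$. Lemma 3.2(c) also gives $[\mathcal LU_j]_i\lesssim2^{3i/2}2^{-(j-i)/10}$. Then (3.3) with $n=i$ yields $[F]_i\lesssim2^{3i/2}$. For small $\kappa$, both bounds improve on (3.5) by a factor $C'2^{-i/40}$, which is at most one for $i\ge j_0$. The last assertion follows by summing the tails in (3.3). ∎

### 3.4. Uniqueness

Now take $J=\infty$, $\mathsf B=\Delta^2$, $\mathsf M=-\Delta$, $A_\lambda=A$ and $\zeta=0$.

**Definition 3.4.** A *solution* up to $\tau=\tau_M\wedge T$ is a continuous $\mathcal C$-valued process $X$, adapted to a filtration in which $\mathcal W$ is a cylindrical Brownian motion, with the following almost sure properties on $[0,\tau]$.

- The limit $\mathcal A_t=\lim_n\int_0^tF_n(X)\,ds$ exists in each block, uniformly in time.
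- $X(t)=X(0)-\int_0^t\Delta^2X\,ds+\Delta\mathcal A_t+\sqrt2\operatorname{div}\mathcal W_t$.
- $\mathsf N:=\sup_{i<j}\big(2^{-8i/5}[F]_i+2^{j/6-3i/4}[S_j]_i\big)<\infty$.

Here $F\,dt$ stands for $d\mathcal A$, and integrals against it are Young integrals.

These integrals make sense. The blocks of $\mathcal A$ are $\frac35$-Hölder, and the equation gives, as in Lemma 3.2(a),
$$\mathsf N':=\sup_{l,\,s\ne t}\frac{\|X_l(t)-X_l(s)\|_\infty}{2^{(1/2+\kappa)l}(2^{4l}|t-s|)^{9/20}}<\infty .$$
Since $\mathcal A$ has zero quadratic variation, Itô's formula identifies $\mathcal M^\Psi$ with $-\sqrt2\int\langle\nabla D\Psi,d\mathcal W\rangle$. So (3.4) and Lemma 3.2 hold with finite random constants. The series in (3.3) and (3.7) then converge absolutely in each $[\cdot]_i$, and both identities hold.

**Proposition 3.5.** *The law of a solution is determined by the law of $X(0)$.*

*Proof.* The conditions on $(X,\mathcal W)$ are pathwise, so by the Yamada–Watanabe argument it suffices to prove pathwise uniqueness. Let $X,X'$ have the same noise and initial value. Stop both at the first time $\rho$ when either solution ends, or when the running value of $\mathsf N+\mathsf N'$ for either exceeds $M'$.

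Suppose they agree up to $t_0\wedge\rho$. Work on $[t_0,t_0+2^{-4j_1}]\cap[0,\rho]$, with $j_1$ to be chosen. Write $R^\circ=R(X)-R(X')$ and
$$\mathsf D=\sup_{j_1\le i<j}\big(2^{-8i/5}[F^\circ]_i+2^{j/6-3i/4}[S_j^\circ]_i\big)\le2M' .$$
The difference $X^\circ$ starts from zero and solves $dX^\circ=-\Delta^2X^\circ dt+\Delta\,d\mathcal A^\circ$. For any equation $dZ=-\mathsf BZ\,dt+d\Upsilon$ with $\Upsilon_0=0$,
$$Z_t=e^{-t\mathsf B}(Z_0+\Upsilon_t)+\int_0^t\mathsf Be^{-(t-s)\mathsf B}(\Upsilon_t-\Upsilon_s)\,ds.\tag{3.8}$$
This gives $\|X_l^\circ\|_\infty\le C2^{l/2}\mathsf D$. The equation then gives, for $j\ge l\vee j_1$ and $|t-s|\le2^{-4j}$,
$$\|X^\circ_l(t)-X^\circ_l(s)\|_\infty\le C2^{l/2}(2^{4j}|t-s|)^{3/5}\,\mathsf D .$$

Monomials are polynomials in the blocks. Hence rules 1 and 5 and Lemma 3.2(a) hold for differences, with an extra factor $\mathsf D$. In particular, the bracket rate of $(\mathcal M^\Psi)^\circ$ is at most $Cw^2\mathsf D^2$. Burkholder's inequality gives (3.4) for these martingales with a variable $\Xi^\circ$ satisfying $\mathbb E(\Xi^\circ)^p\le C\,\mathbb E\mathsf D^p$, for a fixed large $p$.

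For Young integrals, write $(\Phi R)^\circ=\Phi^\circ R(X)+\Phi(X')R^\circ$. The bisection argument gives
$$[(\Phi R)^\circ]_j\lesssim z\big(\mathsf D\,[R(X)]_j+[R^\circ]_j\big).$$
So Lemma 3.2(c) holds for differences with the factor $\mathsf D+\Xi^\circ$. All constants depend only on $\kappa,M,M',T$, because the martingales enter only through their differences.

These are the only bounds that were applied to the terms of (3.3) and (3.7). We obtain
$$[S_j^\circ]_i\lesssim(\mathsf D+\Xi^\circ)2^{3i/4-j/5},\qquad [F^\circ]_i\lesssim(\mathsf D+\Xi^\circ)2^{3i/2}.$$
Therefore $\mathsf D\le C'2^{-j_1/40}(\mathsf D+\Xi^\circ)$. Taking $L^p$ norms shows that $\mathsf D=0$ for a large deterministic $j_1$. Iterate in time and let $M'\to\infty$. ∎

## 4. Static replacement

We return to the spin system. In Sections 4 and 5, $\Lambda=N^\kappa$ and $\lesssim$ allows a factor $C'\Lambda^C$. *Negligible* means $O(N^{-p})$ for every $p$. A bar denotes a spatial average. Norms of lattice functions use counting measure.

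Since $\hat{\mathfrak K}$ decays rapidly, we can choose $2^J=\lambda^{1+o(1)}$ so that replacing $\hat{\mathfrak K}(k/\lambda)$ by
$$\hat K(k)=\hat{\mathfrak K}(k/\lambda)\varrho(k/2^{J-1})$$
changes $\mathcal H$, the rates and $X^N$ negligibly. The law of the process up to time $\Theta T$ then changes negligibly in total variation. We make this replacement. With $|k|_N^2=4N^2\sum_i\sin^2(\pi k_i/N)$, set
$$\mathsf B=\lambda^2|k|_N^2(1-\hat K),\qquad \mathsf M=\beta|k|_N^2\hat K,\qquad X^\lambda=\beta X^N .$$

### 4.1. The random reference measure

Let $\zeta$ be the centred Gaussian field with no constant mode and covariance multiplier $\beta\lambda^{-2}\hat K$. Put
$$X=X^\lambda+\zeta,\qquad \phi_x=\lambda^{-1}X(x/N),\qquad m=\tanh\phi,\qquad \chi=1-m^2,\qquad \omega=\frac{\sigma-m}\chi .$$
Thus $\phi$ is $\beta K\sigma$ plus a Gaussian field whose covariance on mean-zero functions is $\beta K$.

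Under $\mu\otimes Q$, the quadratic terms in $\sigma$ cancel in the joint density of $(\sigma,\phi)$. The conditional law $\nu_\phi$ of $\sigma$ given $\phi$ is therefore the product measure with means $m_x$, conditioned on $\bar\sigma=\bar\phi/\beta$.

We use three notions of regularity.

- $\sigma$ is *good* if $\|X^\lambda\|\le M$ and $|\sum_B(\sigma-K\sigma)|\le3\Lambda r^2$ for all cubes $B$, where $r$ is the side of $B$.
- $\phi$ is *good* if $\|\phi\|_\infty+\gamma^{-1}\|\nabla\phi\|_\infty\le\Lambda^2\gamma^{3/2}$.
- $(\sigma,\phi)$ is *good* if $\phi$ is good and $|\sum_B(\sigma-m)|\le5\Lambda r^2$ for all cubes.

If $\sigma$ is good, then $(\sigma,\phi)$ is good outside an event of negligible $Q$-probability. This follows from Gaussian tail bounds and the estimate
$$|\phi-m|+|\beta-1||K\sigma|\lesssim\gamma^{9/2}\ll N^{-1}.$$

In Appendix A we check (3.1) and construct a force $F$ satisfying (R1). The field $m^F=\phi/\beta-\lambda^{-3}F(X)$ satisfies, for good $\phi$,
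$$m^F=m-m^2\,\frac{\bar\sigma-\bar m}{\bar\chi}+(\text{a constant in space})+O(\Lambda^C\gamma^{21/2}).\tag{4.1}$$

For $f\ge0$ write $\mathcal D_\nu(f)=\sum_b\nu[(\sqrt{f^b}-\sqrt f)^2]$.

**Lemma 4.1 (Integration by parts).** *Suppose that $\nu^b\le2\nu$ and $(\nu g_b)^b=-\nu g_b$ for every $b$. Then*
$$\Big|\nu\Big[f\sum_bg_b\Big]\Big|^2\le C\,\mathcal D_\nu(f)\;\nu\Big[f\sum_bg_b^2\Big].$$

*Proof.* We have $\nu[fg_b]=\frac12\nu[(f-f^b)g_b]$. Factor $f-f^b$ as a difference of squares and apply the Cauchy–Schwarz inequality. ∎

For fixed $\phi$, say that a function $W$ has *cost* $\mathsf c$ if $|\nu_\phi[fW]|^2\le\mathsf c^2\,\nu_\phi[f]\,\mathcal D_{\nu_\phi}(f)$ for all $f\ge0$. Costs are subadditive.

For $b=(x,y)$ put $q_b=\omega_x\omega_y$ and $\chi_b=\chi_x\chi_y/(1-m_xm_y)$. The addition formula for $\tanh$ gives
$$I_b:=\frac{2\nabla_b\sigma}{1+e^{\nabla_b\sigma\nabla_b\phi}}=\nabla_b\sigma-(1-\sigma_x\sigma_y)\tanh\nabla_b\phi=\chi_b\big(\nabla_b\omega+q_b\nabla_bm\big).\tag{4.2}$$
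The first expression shows that $\nu_\phi I_b$ is odd under the exchange. By Lemma 4.1, for good $\phi$ the sum $\sum_b\alpha_bI_b$ has cost $C\|\alpha\|_2$, for any coefficients depending only on $\phi$.

### 4.2. Concentration estimates

**Lemma 4.2.** *Let $\phi$ be good. There are functions $q_b^*$ and a number $\theta$, with $|\theta|\lesssim\gamma^{9/2}$, such that:*

1. *$\sum_b\alpha_bq_b^*$ has cost $\lesssim\|\alpha\|_2$ for all coefficients $\alpha$;*
2. *$|q_b-q_b^*-\theta^2|\lesssim N^{-3}$ whenever $(\sigma,\phi)$ is good.*

*Proof.* Choose integers $r_0<\dots<r_n=N$ with $r_0\asymp\Lambda^2$ and $2\le r_{p+1}/r_p\le4$. For $b=(x,y)$ let $B_p=x+[0,r_p)^3$. Let $\nu_p$ be $\nu_\phi$ conditioned on the spins outside $B_p$. Define $\theta_p\in[-\infty,\infty]$ by
$$\sum_{B_p}\tanh(\phi+\theta_p)=\sum_{B_p}\sigma .$$
Then $\theta:=\theta_n$ depends only on $\phi$, and $|\theta|\le2|\bar\phi/\beta-\bar m|\lesssim\gamma^{9/2}$.

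Put $\varepsilon_p=10\Lambda/r_p$, $\mathbf 1_p=\mathbf 1\{|\theta_p|\le\varepsilon_p\}$ and $q^p=\nu_p[q_b]$. For a good pair, every $\mathbf 1_p$ equals one. When $\mathbf 1_p=1$, Lemma B.2 gives
$$q^p=\mathsf h(\theta_p)+O(r_p^{-3}),\qquad \mathsf h(s)=\frac{\tanh^2s}{(1+m_x\tanh s)(1+m_y\tanh s)}.\tag{4.3}$$
Define
$$q_b^*=(q_b-q^0)+\sum_{p<n}w_{b,p},\qquad w_{b,p}=\mathbf 1_{p+1}\big(\mathbf 1_pq^p-\nu_{p+1}[\mathbf 1_pq^p]\big).$$

Suppose that $\mathbf 1_{p+1}=1$. Let $Z$ be the average of $\sigma-\tanh(\phi+\theta_{p+1})$ over $B_p$. The measure $\nu_{p+1}$ is the product measure with field $\phi+\theta_{p+1}$, conditioned on an event of probability at least $cN^{-3/2}$ (Lemma B.2). Hoeffding's inequality gives
$$\nu_{p+1}(|Z|>s)\le CN^{3/2}e^{-r_p^3s^2/2}.$$

If $|Z|\le\varepsilon_p/4$, then $|\theta_p-\theta_{p+1}|\le2|Z|$ and $\mathbf 1_p=1$. So $\nu_{p+1}(\mathbf 1_p=0)$ is negligible. For a good pair the sum telescopes, and $q_b-q_b^*$ equals $q^n$ up to a negligible error. Now (4.3) proves assertion 2.

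Treating $|Z|\le\varepsilon_p/4$ and its complement separately, we also get
$$|\mathbf 1_pq^p-\mathsf h(\theta_{p+1})|\le C\varepsilon_p|Z|+Cr_p^{-3}.$$
Thus $w_{b,p}$ is centred and subgaussian under $\nu_{p+1}$, with variance parameter $\lesssim r_p^{-5}$. The entropy inequality and Lemma B.1 give
$$|\nu_{p+1}[fw_{b,p}]|^2\lesssim r_p^{-5}\,\nu_{p+1}[f]\operatorname{Ent}_{\nu_{p+1}}(f)\lesssim r_p^{-3}\,\nu_{p+1}[f]\sum_{b'\subset B_{p+1}}\nu_{p+1}\big[(\sqrt{f^{b'}}-\sqrt f)^2\big].$$

Each bond lies in $O(r_p^3)$ of the cubes $B_{p+1}$. By the Cauchy–Schwarz inequality, $\sum_b\alpha_bw_{b,p}$ has cost $\lesssim\|\alpha\|_2$. The same argument applies to the bounded function $q_b-q^0$, since $r_0\lesssim1$. There are $O(\log N)$ scales, so assertion 1 follows. ∎

### 4.3. Comparison of the generators

For a polynomial $\Psi$ of $\Pi_JX$, let $\|\Psi\|_*$ be the supremum of $Q[\|\mathsf MD\Psi\|_{L^{6/5}}^4]^{1/4}$ over configurations with $\|X^\lambda\|\le M$.

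**Proposition 4.3 (Static replacement).** *There are functions $W$ and $\Sigma\ge0$ of $\sigma$ such that*
$$|\mu[fW]|^2\le\mathcal D_\mu(f)\,\mu[f\Sigma]\qquad\text{for all }f\ge0,\tag{4.4}$$
*and such that, on good configurations,*
$$\Theta\Sigma\lesssim\gamma^5\|\Psi\|_*^2,\qquad \big|\Theta L\widetilde\Psi-\widetilde{\mathcal L\Psi}-\Theta W\big|\lesssim\lambda^{-1/2}\|\Psi\|_* .\tag{4.5}$$

*Proof.* Set $V=\beta\nabla K\partial_\phi\Psi$ and $v=\nabla^*V$, where $\nabla^*$ is the adjoint of the lattice gradient. Then $v_x=\lambda N^{-5}\mathsf MD\Psi(x/N)$.

Lattice averages of $|\mathsf MD\Psi|^p$ are bounded by a constant times its integral, because all frequencies are $o(N)$. Together with the discrete Sobolev inequality, this gives
$$\Theta\|V\|_2^2\le C\Theta\|v\|_{6/5}^2\le C\|\mathsf MD\Psi\|^2_{L^{6/5}},\qquad \Theta\|v\|_1\le C\lambda^3\|\mathsf MD\Psi\|_{L^{6/5}}.\tag{4.6}$$
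So a pointwise error $\lesssim\gamma^{21/2}\|v\|_1$ is acceptable in (4.5).

*The two generators.* Gaussian integration by parts in $\zeta$ removes the second derivatives from $\mathcal L$:
$$\widetilde{\mathcal L\Psi}=-\Theta\,Q\Big[\sum_x(\sigma-m^F)_xv_x\Big].$$

For the Kawasaki generator, interpolate linearly between $\sigma$ and $\sigma^b$ and use the Cameron–Martin formula. The result is
$$\widetilde\Psi^b-\widetilde\Psi=-\nabla_b\sigma\,Q[(1+\rho_b)V_b],\qquad Q[\rho_b^2]\le C\gamma^5.\tag{4.7}$$
The last bound holds because $\nabla_b\phi$ has $Q$-variance $O(\gamma^5)$.

Let $g_b=c_b(\widetilde\Psi^b-\widetilde\Psi)+Q[I_bV_b]$. Reversibility and (4.2) show that $\mu g_b$ is odd under the exchange. On good pairs,
$$|c_b-1|+|I_b-\nabla_b\sigma|\lesssim\gamma^{5/2}.$$
Hence $\sum_bg_b^2\lesssim\gamma^5Q\|V\|_2^2$ on good configurations. By Lemma 4.1, $\sum_bg_b$ is an admissible contribution to $W$. We have
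$$L\widetilde\Psi-\Theta^{-1}\widetilde{\mathcal L\Psi}=\sum_bg_b+Q[E],\qquad E=\sum_x(\sigma-m^F)_xv_x-\sum_bI_bV_b .$$

*The flow.* Let $\phi$ be good. By (4.1) and $\sigma-m=\omega-m^2\omega$, the first sum in $E$ equals, up to an acceptable error,
$$\sum_x\omega_x(v-\alpha)_x,\qquad \alpha=m^2v-\chi\,\overline{m^2v}/\bar\chi .$$
The charge $\alpha$ has total mass zero. Let $\psi=\nabla(\nabla^*\nabla)^{-1}\alpha$ be the flow of least energy with $\nabla^*\psi=\alpha$. The Sobolev inequality and the $O(N)$ bound on the $\ell^1$ norm of the gradient of the Green function give
$$\|\psi\|_2\le C\|\alpha\|_{6/5}\lesssim\gamma^3\|v\|_{6/5},\qquad \|V-\psi\|_1\le CN\|v\|_1 .$$
Summing by parts and using (4.2), we rewrite $E$, up to the same error, as
$$\sum_bI_b\Big(\frac{V_b-\psi_b}{\chi_b}-V_b\Big)-\sum_b(V-\psi)_b\,\nabla_bm\;q_b .$$

Let $E^*$ be this expression with $q_b^*$ in place of $q_b$. Its first sum has cost $\lesssim\gamma^3\|v\|_{6/5}$. By Lemma 4.2, its second sum has cost $\lesssim\gamma^{5/2}\|v\|_{6/5}$. For a good pair, replacing $q_b$ by $q_b^*$ changes the expression by
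$$\lesssim\theta^2\Big|\sum_xm_x(v-\alpha)_x\Big|+N^{-3}\gamma^{5/2}\|V-\psi\|_1\lesssim\gamma^{21/2}\|v\|_1 .$$

*Conclusion.* Take $W=\sum_bg_b+Q[E^*\mathbf 1\{\phi\text{ good}\}]$. The average of $\mathcal D_{\nu_\phi}(f)$ over $\phi$ is $\mathcal D_\mu(f)$. The Cauchy–Schwarz inequality therefore gives (4.4) with
$$\Sigma=C\sum_bg_b^2+C'\Lambda^C\gamma^5\,Q\|v\|_{6/5}^2 .$$
For good $\sigma$, the pairs that are not good contribute a negligible multiple of $\|\Psi\|_*$, since all coefficients grow polynomially in $N$ and $\phi$. Now (4.6) gives (4.5). ∎

## 5. Boltzmann–Gibbs Principle

**Lemma 5.1.** *With probability tending to one, $\sigma(\Theta t)$ is good for every $t<\tau$.*

*Proof.* We work in microscopic time. Let $p_s$ be the lattice heat semigroup, and let $f=(1-K)\mathbf 1_B$ for a cube $B$ of side $r$. Then
$$\langle f,\sigma(t)\rangle=\langle p_tf,\sigma(0)\rangle-\int_0^t\sum_b(\nabla_bp_{t-s}f)(c_b-1)\nabla_b\sigma\,ds+\mathcal N_t .$$
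The first term is a convex combination of the sums in (H3), so it is at most $\Lambda r^2$ in absolute value, up to a negligible error.

Since $K$ is symmetric, with mass one and absolute second moment $O(\gamma^{-2})$,
$$\|\nabla p_sf\|_1\le Cr^2\min(1,\gamma^{-2}s^{-1}).$$
Before the stopping time, $|c_b-1|\lesssim\gamma^{5/2}$. The integral is therefore $\lesssim\gamma^{1/2}r^2$.

Finally, $\mathcal N_t$ is the terminal value of a martingale with bounded jumps and bracket at most $C\int_0^\infty\|\nabla p_sf\|_2^2\,ds\le Cr^3$. It exceeds $\frac12\Lambda r^2$ in absolute value with negligible probability.

Take a union bound over all cubes and over a time grid of mesh $N^{-4}$. Outside an event of negligible probability, each grid interval contains at most $\Lambda^{1/2}$ jumps. Each jump changes $\langle f,\sigma\rangle$ by $O(1)$. ∎

**Proposition 5.2.** *Under (H2) and (H3), the process $X^\lambda$ is a regularization.*

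*Proof.* Only (R3) remains. By (3.2), $\|\Psi\|_*\le Cw$. By (4.6) and (4.7), the Dynkin martingale of $\widetilde\Psi$ has bracket rate at most $Cw^2$. Its jumps are at most $Cw\Theta^{-1/2}\le Cw2^{-2J}$.

The error is $\int(\Theta L\widetilde\Psi-\widetilde{\mathcal L\Psi})$. By (4.5) and Lemma 5.1, it is enough to bound $\int\Theta W$.

For large $N$ all rates are at least $\frac12$. Thus (4.4) and the Feynman–Kac inequality (B.1) give, for every real $y$,
$$\mathbb E_\mu\exp\Big(\Theta\int_s^t(yW-y^2\Sigma)\Big)\le1 .$$
Optimizing in $y$, we get
$$\mathbb P_\mu\Big(\Big|\int_s^t\Theta W\Big|>\gamma^{a/4}w\sqrt{t-s},\ \ \sigma\text{ good on }[s,t]\Big)\le2\exp\big(-c\Lambda^{-C}\gamma^{-5+a/2}\big).$$

Take the union of these events over the list, the blocks, the lattice points $u$, and times $s,t$ in a grid of mesh $N^{-C}$. There are polynomially many events, so the union satisfies a bound of the same form.

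The relative entropy of the path laws is $H(\mu_0|\mu)\le\gamma^{-5+a}$. By (B.2), the union has $\mathbb P_{\mu_0}$-probability $\lesssim\gamma^{a/2}$. This tends to zero for small $\kappa$.

It remains to remove the grids. On good configurations $|\Theta W|\le N^Cw$, which covers times between points of a fine enough grid. The error is a trigonometric polynomial in $u$ of degree $o(N)$, so its supremum is at most twice its maximum on the lattice. ∎

## 6. Tightness

**Proposition 6.1.** *Consider a regularization whose initial values converge in law in $\mathcal C$. The processes stopped at $\tau_{M+1}$ are tight in $D([0,T];\mathcal C)$. Every limit point is continuous and is a solution up to $\tau_M\wedge T$.*

*Proof.* Apply Section 3 with $M+1$ in place of $M$. The index $j_0$ is tight. For $i\ge j_0$, use (3.8) with $Z=X_i^\lambda$ and $\Upsilon=\mathcal M^{X_i}-\mathsf M\delta_i\int\widetilde F$. In degree one, (3.2) has no loss in $\kappa$. So (3.4) and (3.5) give
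$$\|\Upsilon_t-\Upsilon_s\|_\infty\le C_M\Xi\,2^{(1/2+5\epsilon)i}\big(1+2^{4i}|t-s|\big).$$
For small $\epsilon$, (3.1) then yields
$$\sup_t\|X_i^\lambda(t)\|_\infty\le C\|X_i^\lambda(0)\|_\infty+C_M\Xi\,2^{(1+\kappa)i/2}.$$
The high modes are thus uniformly small in $\mathcal C$, in probability. Each fixed block is bounded, and is asymptotically equicontinuous by Lemma 3.2(a). This proves tightness and continuity of the limits.

Pass to a subsequence along which $j_0$ and the blocks of $\int\widetilde F$ converge jointly with the process. Every fixed mode of $\zeta$ tends to zero. By the last assertion of Proposition 3.3, the limit of $\int\widetilde F$ is $\mathcal A=\lim_n\int F_n(X)$.

For a fixed operator $\Phi$, the proof of Lemma 3.2(b) shows that $\int\widetilde{\Phi F}$ differs from its Riemann sum of mesh $h$ by $O(h^{1/20})+o(1)$. It therefore converges to the Young integral against $\mathcal A$. In particular, (3.5) passes to the limit, and $\mathsf N<\infty$.

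By (R3), the limits of the $\mathcal M^\Psi$ are continuous martingales. Take $\Psi=\langle X,\varphi\rangle$ and $\Psi=\langle X,\varphi\rangle^2$, where $\varphi$ is a trigonometric polynomial. The drift has zero quadratic variation, so comparison with Itô's formula shows that the first martingale has bracket $2t\|\nabla\varphi\|_2^2$ up to $\tau_M\wedge T$. After enlarging the probability space, Lévy's theorem identifies the noise as $\sqrt2\operatorname{div}\mathcal W$. ∎

**Proof of Theorem 2.1.** Both $Y^n$ and $\beta X^N$ are regularizations, and their initial values converge in law to $X^{\rm in}$. By Propositions 6.1 and 3.5, all their limit points have the same law up to $\tau_M\wedge T$. These laws are consistent in $M$ and $T$, so they define $X$ up to its lifetime. For all but countably many $M$, stopping at $\tau_M$ is continuous at almost every path of $X$. Since $\beta\to1$, both assertions follow. ∎

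## Appendix A. Computations involving the generator

For $|k|\asymp2^j\le2^{J+1}$ we have $\mathsf B\asymp2^{2j}\min(2^j,\lambda)^2$. Also $\mathsf M=O(2^{2j})$ and $\hat G=O(2^{-2j})$. Each derivative in $k$ improves these bounds by a factor $2^{-j}$. Poisson summation and integration by parts give (3.1). Up to a negligible error, $G=\beta G_N$.

Let $F^0=\lambda^3(\phi/\beta-m)$ and $\mathfrak c=G(0)=O(\lambda)$. For good $\phi$ we have $|X|\lesssim\lambda^{1/2}$. Up to an error $\lesssim\lambda^{-1/2}$, Taylor's formula gives
$$F^0=\lambda^2(\beta^{-1}-1)X+\tfrac13X^3-\tfrac2{15}\lambda^{-2}X^5=\tfrac13:\!X^3\!:+\,\mathfrak bX-\tfrac43\lambda^{-2}\mathfrak c:\!X^3\!:-\tfrac2{15}\lambda^{-2}:\!X^5\!:,$$
where $\mathfrak b=\lambda^2(\beta^{-1}-1)+\mathfrak c-2\lambda^{-2}\mathfrak c^2$.

Put $\mathfrak c_0=G_N(0)$. By (2.1),
$$\lambda^2(\beta^{-1}-1)=-\mathfrak m(G_N)-A+\lambda^{-2}\mathfrak c_0^2+o(1),\qquad \mathfrak c=\mathfrak c_0+\lambda^{-2}\mathfrak c_0^2+o(1).$$
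The terms in $\mathfrak c_0^2$ cancel, so $\mathfrak b=\mathfrak d_J-A_\lambda$ with $A_\lambda\to A$. Define $F=F_J+S_{J+1}$ with
$$S_{J+1}=\lambda^{-2}\Big(-\tfrac43\mathfrak c:\!X^3\!:-\tfrac2{15}:\!X^5\!:+\tfrac13:\!X^2\!:\,\overline{:\!X^3\!:}\Big).$$
Since $\|G\|_2\le C$, Wick's formula expands the last product into monomials of bounded mass. So (R1) holds.

Finally, $\lambda^3(\bar\sigma-\bar m)=\overline{F^0}$. Hence $\lambda^3m^2(\bar\sigma-\bar m)/\bar\chi$ equals the last term of $S_{J+1}$, up to a spatial constant and an error $\lesssim\lambda^{-1/2}$. This proves (4.1).

## Appendix B. Concentration and entropy inequalities

### B.1. Known inequalities

We use two facts from [KL, Appendix 1]. For the reversible chain with generator $L$ and any function $R$,
$$\log\mathbb E_\mu e^{\int_0^tR}\le t\sup_{f\ge0,\ \mu[f]=1}\Big\{\mu[fR]-\tfrac12\sum_b\mu\big[c_b(\sqrt{f^b}-\sqrt f)^2\big]\Big\}.\tag{B.1}$$
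For any probability measures $\mathbb P,\mathbb P'$ and any event $\mathcal E$,
$$\mathbb P'(\mathcal E)\le\frac{H(\mathbb P'|\mathbb P)+\log2}{\log(1+1/\mathbb P(\mathcal E))}.\tag{B.2}$$

**Lemma B.1.** *Let $\nu$ be a product measure on a cube $B$ of side $r\ge2$, with means $\tanh\phi_x$ and $|\phi_x|\le1$, conditioned on any value of the total spin. Then*
$$\operatorname{Ent}_\nu(f)\le Cr^2\log r\sum_{b\subset B}\nu\big[(\sqrt{f^b}-\sqrt f)^2\big].$$

*Proof.* Regard plus spins as particles. By symmetry, assume that their number $k$ is at most $|B|/2$. We combine three results.

- The measure $\nu$ is homogeneous and strongly log-concave. By [CGM], its bases-exchange walk has modified log-Sobolev constant at least $1/k$.
- By [STY], passing from the modified to the ordinary log-Sobolev inequality costs at most a factor $C\log(1/p)$, where $p$ is the least nonzero transition probability.
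- By the moving particle lemma for bounded fields [Q], the Dirichlet form of exchanging the ends of a path of length $\ell$ is at most $C\ell$ times the sum of the forms of its bonds.

In the bases-exchange walk, each exchange of a particle with a hole has probability of order $1/(k|B|)$. The first two results therefore bound $\operatorname{Ent}_\nu(f)$ by $C|B|^{-1}\log r$ times the sum of the forms of all exchanges in $B$. Apply the third result along coordinate paths. Each path has length at most $3r$, and each bond is used $O(r^4)$ times. ∎

**Lemma B.2.** *Take $n$ independent Bernoulli variables with parameters in a fixed compact subset of $(0,1)$. Suppose their sum $S$ has integer mean $k$. Then $\mathbb P(S=k)\ge cn^{-1/2}$, and conditioning on $S=k$ changes the joint law of any two variables by $O(1/n)$.*

*Proof.* The mode of such a sum is at distance less than one from its mean [Da]. Chebyshev's inequality gives the first claim.

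Omit two variables. By Fourier inversion, the mass function of the remaining sum has second differences $O(n^{-3/2})$. Its first difference changes sign within a bounded distance of $k$, so it is also $O(n^{-3/2})$ near $k$. Dividing by $\mathbb P(S=k)$ gives the second claim. ∎

### B.2. Proof of Proposition 2.2

Here we let the Hubbard–Stratonovich field have a noisy constant mode as well. Then $\mu$ is the mixture of the product measures with means $\tanh(X/\lambda)$, under
$$\pi(dX)\propto e^{-\overline{\mathcal V(X)}}\,\mathsf G(dX),\qquad \mathcal V(x)=\tfrac12(\lambda^2/\beta-1)x^2-\lambda^4\log\cosh(x/\lambda)+\tfrac14\mathfrak c_1^2 .$$
The bar is the lattice average. The centred Gaussian measure $\mathsf G$ has covariance multiplier $\hat G/(1+\hat G)$ for $k\ne0$, and $1$ for $k=0$. Its pointwise variance is $\mathfrak c_1=\mathfrak c+O(1)$.

Fix a small $\epsilon>0$ and put $R=\lambda^{1/2+\epsilon}$. Let $H_4(x;c)=x^4-6cx^2+3c^2$. For $|x|\le R$,
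$$\mathcal V(x)=\tfrac1{12}H_4(x;\mathfrak c_1)+O(\lambda^{1+6\epsilon}).\tag{B.3}$$
The ratio $\mathcal V'(x)/x$ increases with $|x|$ and is positive at $R$. So $\mathcal V\ge\mathcal V_1:=\mathcal V(|\cdot|\wedge R)$, and $\mathcal V_1$ is $CR^3$-Lipschitz.

We bound the partition function by a frequency splitting, as in Nelson's classical argument. Write $X=X_<+X_>$, cutting at $|k|=\lambda^{3/4}$. The pointwise variance of $X_<$ is $c_<=O(\lambda^{3/4})$. We claim that
$$\mathbb E\,\mathcal V_1(x+X_>(u))\ge-C\lambda^{3/2}\qquad\text{for every }x .$$
For $|x|\le R/2$, this follows from (B.3) and $H_4(x;c_<)\ge-6c_<^2$. For $|x|>R/2$, Gaussian tails show that the expectation is positive.

The covariance operator of $X_>$ is $O(\lambda^{-3/2})$. Gaussian concentration, conditionally on $X_<$, gives
$$\log\mathsf G\big[e^{-\overline{\mathcal V}}\big]\le C\lambda^{3/2}+CR^6\lambda^{-3/2}\le C\lambda^{3/2+6\epsilon}.$$

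Suppose first that $X^{\rm in}$ is a trigonometric polynomial. Let $\pi_0$ be $\mathsf G$ conditioned on its modes $|k|\le k_0$ lying in a fixed small neighbourhood of those of $X^{\rm in}$. Then $H(\pi_0|\mathsf G)=O(1)$. Integrating the other modes in (B.3) gives $\pi_0[\overline{\mathcal V}]=O(\lambda^{1+6\epsilon})$. Let $\mu_0$ be the corresponding mixture of product measures. For small $\epsilon$ and large $N$,
$$H(\mu_0|\mu)\le H(\pi_0|\pi)\le C\lambda^{3/2+6\epsilon}\le\gamma^{-5+a}.$$

With high probability $\|X\|_\infty\le R$. Since $\|(1-K)\mathbf 1_B\|_1\le C\gamma^{-1}r^2$, the conditional means of the sums in (H3) are $o(r^2)$. Hoeffding's inequality then gives (H3).

Applied block by block, the same inequality shows that $\|X^N(0)-KX\|\to0$ in probability. Gaussian tail bounds make $\|KX-X^{\rm in}\|$ arbitrarily small in probability, once $k_0$ and $N$ are large and the neighbourhood is small. Trigonometric polynomials are dense in $\mathcal C$, so a diagonal choice gives (H1) for every $X^{\rm in}$. ∎

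## References

- [BB] R. Bauerschmidt, T. Bodineau. A very simple proof of the LSI for high temperature spin systems. *J. Funct. Anal.* 276 (2019).
- [BCCH] Y. Bruned, A. Chandra, I. Chevyrev, M. Hairer. Renormalising SPDEs in regularity structures. *J. Eur. Math. Soc.* 23 (2021).
- [BPRS] L. Bertini, E. Presutti, B. Rüdiger, E. Saada. Dynamical fluctuations at the critical point: convergence to a nonlinear stochastic PDE. *Theory Probab. Appl.* 38 (1993).
- [CGM] M. Cryan, H. Guo, G. Mousa. Modified log-Sobolev inequalities for strongly log-concave distributions. *Ann. Probab.* 49 (2021).
- [CY] C.-C. Chang, H.-T. Yau. Fluctuations of one dimensional Ginzburg–Landau models in nonequilibrium. *Comm. Math. Phys.* 145 (1992).
- [Da] J. N. Darroch. On the distribution of the number of successes in independent trials. *Ann. Math. Statist.* 35 (1964).
- [Du] P. Duch. Flow equation approach to singular stochastic PDEs. arXiv:2109.11380.
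- [FR] J. Fritz, B. Rüdiger. Time dependent critical fluctuations of a one-dimensional local mean field model. *Probab. Theory Related Fields* 103 (1995).
- [GJ] P. Gonçalves, M. Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. *Arch. Ration. Mech. Anal.* 212 (2014).
- [GLP] G. Giacomin, J. L. Lebowitz, E. Presutti. Deterministic and stochastic hydrodynamic equations arising from simple microscopic model systems. In *Stochastic Partial Differential Equations: Six Perspectives*, AMS, 1999.
- [GMW] P. Grazieschi, K. Matetski, H. Weber. The dynamical Ising–Kac model in 3D converges to $\Phi^4_3$. *Probab. Theory Related Fields* 191 (2025).
- [GuJ] M. Gubinelli, M. Jara. Regularization by noise and stochastic Burgers equations. *Stoch. PDE Anal. Comput.* 1 (2013).
- [I] M. Iberti. *Ising–Kac Models Near Criticality*. PhD thesis, University of Warwick, 2018.
- [JM] M. Jara, O. Menezes. Non-equilibrium fluctuations for a reaction-diffusion model via relative entropy. arXiv preprint, 2018.
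- [KL] C. Kipnis, C. Landim. *Scaling Limits of Interacting Particle Systems*. Springer, 1999.
- [Ku] A. Kupiainen. Renormalization group and stochastic PDEs. *Ann. Henri Poincaré* 17 (2016).
- [MW] J.-C. Mourrat, H. Weber. Convergence of the two-dimensional dynamic Ising–Kac model to $\Phi^4_2$. *Comm. Pure Appl. Math.* 70 (2017).
- [Q] J. Quastel. Bulk diffusion in a system with site disorder. *Ann. Probab.* 34 (2006).
- [RYZ] M. Röckner, H. Yang, R. Zhu. Conservative stochastic two-dimensional Cahn–Hilliard equation. *Ann. Appl. Probab.* 31 (2021).
- [STY] J. Salez, K. Tikhomirov, P. Youssef. Upgrading MLSI to LSI for reversible Markov chains. *J. Funct. Anal.* 285 (2023).
- [W] Z. Wu. Fluctuating hydrodynamics of the Ising–Kac–Kawasaki model and nonlinear fluctuations near criticality. arXiv:2511.15263.
- [Z] Q. Zhang. Stochastic Cahn–Hilliard equation and $\phi^4_1$ Gibbs measure from one-dimensional Ising–Kac–Kawasaki dynamics. arXiv:2603.29923.
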